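\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\up}{\upsilon}
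\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\dv}{div}

\title[Catenoidal Pinch-off of a Liquid Drop]{Catenoidal Pinch-off of a Liquid Drop: Curvature Blow-up with Bounded Pressure in the Euler Equations with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Breakdown criteria of Beale--Kato--Majda type, such as that of Luo and Zhou \cite{LZ}, show that an irrotational solution of the incompressible Euler equations with surface tension can become singular only through its free surface. They do not say which singularities occur.

We prove that a bounded, simply connected drop in $\R^3$ can break in two in finite time, starting from irrotational data in $H^s$ with $s$ arbitrarily large. The neck is asymptotically a catenoid of radius comparable to $|t|^m/|\log|t||$, where $m$ is a large even integer, and the second fundamental form blows up at the reciprocal rate. At the same time the velocity tends to zero, and the pressure and the mean curvature stay uniformly Lipschitz. After the singular time the liquid moves on as two smooth drops, and no energy is lost.

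\noindent\textbf{Keywords.} Pinch-off, Curvature Blow-up, Incompressible Euler Equations, Surface Tension, Catenoid.

\noindent\textbf{2020 Mathematics Subject Classification.} 35Q31, 35R35, 35B44, 76B45
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A drop of ideal liquid in vacuum, held together by surface tension, fills a bounded domain $\DD_t\subset\R^3$. Its velocity $u$ and pressure $p$ obey
\begin{equation}\label{euler}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla p=0,\quad \nabla\cdot u=0,&\text{in }\DD_t,\\
V=u\cdot n,\quad p=\sigma\HH,&\text{on }\Gamma_t:=\p\DD_t.
\end{cases}
\end{equation}
Here $\sigma>0$, $n$ is the outer unit normal and $V$ is the normal speed of $\Gamma_t$. We write $\Theta$ for the second fundamental form and $\HH=\operatorname{tr}\Theta$, so that $\HH=2$ on the unit sphere.

\subsection{Reduction to the Moving Surface}
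All flows in this paper are irrotational. We may reverse time, and by rescaling time we may take $\sigma=1$ in the proofs. Any moving domain of constant volume determines a potential $\phi$, up to a function of $t$, through $\Delta\phi=0$ and $\p_n\phi=V$. Set
\[
u=\nabla\phi,\qquad P=\p_t\phi+\tfrac12|u|^2,\qquad \EE=\HH+P|_{\Gamma_t}.
\]
Then $u$ and $p=c(t)-P$ solve \eqref{euler} exactly when $\EE=c(t)$. We call $\EE$ the \emph{residual} of the moving surface, and we consider it modulo functions of $t$.

We use the local theory in the following form; see \cite{BG,CS07,SZ3} for well-posedness and \cite{SZ1,JL} for the propagation of regularity.
\begin{itemize}
\item[(LT)] Smooth data with embedded boundary generate a unique smooth solution for a short time, and it depends continuously on the data. The solution can be continued smoothly as long as $\Gamma_t$ has a tubular neighborhood of fixed width and $(u,\Gamma_t)$ stays bounded in $H^6\times H^7$.
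\end{itemize}

\subsection{Main Results}
\begin{theorem}\label{main}
Let $\sigma>0$, $s\geq3$ and $3<q<\infty$. For every sufficiently large even integer $m$ there are $T>0$ and an irrotational solution $(u,\Gamma_t)\in C([-T,0);H^s\times H^{s+1})$ of \eqref{euler} with the following properties.
\begin{itemize}
\item[a.] Each $\Gamma_t$ is an embedded sphere, invariant under rotations about the $x_3$-axis and under reflection in $\{x_3=0\}$.
\item[b.] The section $\DD_t\cap\{x_3=0\}$ is a disc. Its radius $a_*(t)$ satisfies
\[
C_m^{-1}\frac{|t|^m}{|\log|t||}\leq a_*(t)\leq C_m\frac{|t|^m}{|\log|t||}.
\]
As $t\nearrow0$, the surfaces $a_*^{-1}\Gamma_t$ converge in $C^2_{\rm loc}$ to the catenoid $\{(x_1^2+x_2^2)^{1/2}=\cosh x_3\}$, and $a_*\max_{\Gamma_t}|\Theta|\to\sqrt2$.
\item[c.] There are two strictly convex bodies $B_0$, $B_0'$ with analytic boundaries, touching only at the origin, such that $\Gamma_t\to\p B_0\cup\p B_0'$ in the Hausdorff distance, and in $C^2$ away from the origin.
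\item[d.] $\|u(t)\|_{W^{1,q}(\DD_t)}\to0$ as $t\nearrow0$, and
\[
\sup_{-T\leq t<0}\Big(\|p\|_{W^{1,\infty}(\DD_t)}+\|p\|_{W^{2,q}(\DD_t)}+\|\HH\|_{H^2(\Gamma_t)}+|t|\,\|\nabla u\|_{L^\infty(\DD_t)}\Big)<\infty.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The vorticity, the $W^{1,q}$-norm of the velocity, the pressure gradient and the mean curvature therefore do not control $\Theta$, even when taken together. The waist is a material circle that shrinks to a point, so $\int_{-T}^0\|\nabla u\|_{L^\infty}dt=\infty$. By (d), this integral diverges only logarithmically.
\end{remark}

The second result says that the drop really comes apart.

\begin{theorem}\label{main2}
The solution of Theorem \ref{main} extends to $[-T,T]$, after reducing $T$, so that for $t>0$ it consists of two smooth drops with disjoint closures. The extension solves \eqref{euler} in the sense of distributions, and its energy $\frac12\int_{\DD_t}|u|^2+\sigma|\Gamma_t|$ is constant on $[-T,T]$.
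\end{theorem}

\begin{remark}
The results have three limitations. The data have arbitrarily high but finite regularity; we do not reach $C^\infty$. The neck is linearly unstable, so we do not expect this singularity to be generic. Finally, $\Gamma_t$ is a closed surface, and we do not decide whether the curvature can blow up while the surface remains a graph, as in the setting of \cite{LZ}.
\end{remark}

\subsection{History and Background}
The criterion of Beale--Kato--Majda \cite{BKM}, extended to fixed bounded domains by Ferrari \cite{Fe}, has several free-boundary counterparts. For $\sigma=0$ see Wang--Zhang--Zhao--Zheng \cite{WZZZ} and Ifrim--Pineau--Tataru--Taylor \cite{IPTT}. For $\sigma>0$, Luo--Zhou \cite{LZ} treat graphs, while Julin--La Manna \cite{JL} and Hao--Luo--Yang \cite{HLY} treat closed surfaces. Each criterion contains alternatives that concern the surface, and one would like to know how these are realized.

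For $\sigma>0$ we know of three constructions. In the splash singularity of Castro--C\'ordoba--Fefferman--Gancedo--G\'omez-Serrano \cite{CCFGG} and Coutand--Shkoller \cite{CS14}, the surface touches itself but remains smooth. Luo--Yang \cite{LY} construct a toroidal cavity that collapses onto a circle. That collapse is driven by inertia: kinetic energy concentrates and the pressure blows up. Carballeira--Castro-L\'opez--Garc\'ia-Ju\'arez--G\'omez-Serrano--Pasquariello \cite{CCGGP} construct planar self-similar waves that form a corner. Their fluid fills an unbounded wedge-like domain, and the velocity blows up.

The breaking of a liquid neck has been studied since Plateau and Rayleigh; see the review \cite{Eg}. The natural scaling of \eqref{euler} suggests a neck radius of order $|t|^{2/3}$ \cite{KM}, and self-similar pinch-off at this rate was computed numerically by Chen--Steen \cite{ChS} and Day--Hinch--Lister \cite{DHL}. We are not aware of an earlier proof that a bounded drop governed by \eqref{euler} can break.

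\subsection{What is New?}
Our singularity is not self-similar. The neck is much thinner than $|t|^{2/3}$, so inertia is negligible there and the neck stays close to a minimal surface. It closes because the two halves of the drop approach each other, and the unstable catenoid spanning the gap between them shrinks with the gap. This is how the curvature can blow up while the pressure stays bounded.

Several general ideas come from elsewhere. Joining tangent surfaces by small catenoids is classical for constant mean curvature \cite{Ka,MPP}. Blow-up along a concentrating stationary profile, with a free rate and finite regularity, goes back to Krieger--Schlag--Tataru \cite{KST}, and a logarithmic nonlocal equation for the scale appears in D\'avila--del Pino--Wei \cite{DDW}. Singularities with bounded mean curvature are known for mean curvature flow \cite{St}. We solve backward from the singular time as in Merle \cite{Me}, use a very accurate approximate solution as in Grenier \cite{Gr}, and remove an unstable mode by shooting as in C\^ote--Martel--Merle \cite{CMM}. The high-order energy is that of Shatah--Zeng \cite{SZ1}.

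\subsection{Organization}
Section \ref{sec2} contains the preliminaries and an outline. Section \ref{sec3} constructs approximate solutions of arbitrary accuracy, and Section \ref{sec4} corrects them to an exact solution. Theorems \ref{main} and \ref{main2} are deduced in Section \ref{sec5}.

\subsection{A List of Notations}
\begin{itemize}
\item $x=(x',x_3)$ and $r=|x'|$. \emph{Symmetric} means having the invariances in Theorem \ref{main}(a). A superscript $+$ denotes the part of a set in $\{x_3\geq0\}$.
\item $D_t=\p_t+u\cdot\nabla$, and $\NN$ is the Dirichlet-to-Neumann operator.
\item $\chi$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\item $A\approx B$ means $cB\leq A\leq CB$. The symbol $*$ denotes a contraction with coefficients polynomial in $n$.
\end{itemize}

\section{Some Auxiliary Results and an Overview of the Strategy}\label{sec2}

\subsection{The Linearized Operator}
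Consider a one-parameter family of moving domains of constant volume. Let $Y$ be the variation of the boundary, $\zeta=Y\cdot n$, and let $\theta$ be the variation of $\phi$ at a fixed point. Differentiating $\p_t\mathbf 1_{\DD}+\nabla\cdot(u\mathbf 1_{\DD})=0$ in the parameter gives
\begin{equation}\label{kin}
\Delta\theta=0,\qquad \p_n\theta=\KK\zeta:=D_t\zeta+\zeta\dv_\Gamma u,
\end{equation}
that is, $D_t(\zeta\,dS)=\p_n\theta\,dS$. The variation of $\EE$ along $Y$ is $\LL\zeta+Y^\top\cdot\nabla_\Gamma\EE$, where $Y^\top$ is the tangential part of $Y$ and
\begin{equation}\label{lin}
\LL=J+I,\qquad J\zeta=-\Delta_\Gamma\zeta-|\Theta|^2\zeta,\qquad I\zeta=D_t\theta+\tau\zeta,\qquad \tau=\p_nP .
\end{equation}
The operator $\LL$ acts on functions of mean zero, and $\LL\zeta$ is defined modulo functions of $t$.

Let $\CC_a$ be the catenoid $r=a\cosh\up$, $x_3=a\up$, with the liquid on the side of the axis. On axisymmetric functions its Jacobi operator is
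\begin{equation}\label{cat}
J_\CC=-r^{-2}(\p_\up^2+2\sech^2\up),
\end{equation}
with kernel spanned by $\tanh\up$ and $Z=1-\up\tanh\up$. The normal speed of $\CC_{a(t)}$ is $\dot aZ$.

\subsection{A Drop in Grazing Contact with a Plane}
\begin{lemma}\label{graze}
For each large even $m$ there is a smooth axisymmetric irrotational solution $B_t$, $|t|\leq T$, which is at rest at $t=0$, has analytic boundary at that time, and satisfies $B_{-t}=B_t$. Its lowest point is $(0,0,d(t))$, where
\[
d(t)=c_mt^m+O(t^{m+2}),\qquad 0<c_m<1.
\]
The solution is within $1/m$ of the static unit ball centered at $e_3$, in the $C^m$-norm in space and time.
\end{lemma}
\begin{proof}
Start at rest from the radial graph $1+\sum_{l=2}^{m/2+1}y_lP_l(\cos\vartheta)$ over the unit sphere, where $P_l$ are the Legendre polynomials. By reversibility and uniqueness the domain is even in $t$. Let $z(t)$ be the height of its south pole. The derivatives $z^{(2i)}(0)$, $1\leq i\leq m/2$, are obtained from the data by solving finitely many elliptic problems. Hence they are smooth functions of $y$ that vanish at $y=0$.

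By \eqref{kin}--\eqref{lin}, the linearized solution is $\sum y_lP_l\cos\omega_lt$ with $\omega_l^2=l(l-1)(l+2)$. The differential at $y=0$ is therefore the matrix $\big((-1)^{l+1}(-\omega_l^2)^i\big)_{i,l}$, which is invertible by Vandermonde's formula. So we can choose $y$ arbitrarily small with $z^{(2i)}(0)=0$ for $i<m/2$ and $z^{(m)}(0)>0$. Translate so that $z(0)=0$, and take $T$ small.
\end{proof}

We write $S_t=\p B_t$, and a subscript $0$ marks the quantities of this flow: $\phi_0,u_0,P_0,\LL_0$, and so on. Its smooth fields are extended smoothly to $\R^3$. The lower part of $S_t$ is a graph $x_3=h_0(t,r)$ with $h_0-d\approx r^2$.

\subsection{Weighted Classes}
From now on $t>0$, and the singular time is approached as $t\searrow0$. Every object depends on $m$ and is defined for $0<t\leq T$, where $T=T(m)$ is reduced whenever necessary. \emph{The constants $C,c$ never depend on $m$ or $t$}, and $o(1)$ refers to $t\to0$ with $m$ fixed. Put
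\[
\beta=\frac mt,\qquad L=\log\frac1d,\qquad \rho=d^\kappa,\qquad \gamma=\frac\kappa2,
\]
where $\kappa\in(0,\frac14)$ is a small absolute constant, fixed in Lemma \ref{outer}. For fixed $j$ and $\delta>0$, and for large $m$,
\begin{equation}\label{dbounds}
\dot d=(1+o(1))\beta d,\qquad |d^{(j)}|\leq C_j\beta^jd,\qquad L=o(\beta),\qquad \beta\leq d^{-\delta}.
\end{equation}
Lemma \ref{outer} will produce a neck radius $a(t)$ with
\begin{equation}\label{abounds}
a\approx d/L,\qquad |a^{(j)}|\leq C_j\beta^ja .
\end{equation}
We use the weight $R=(|x|^2+a^2)^{1/2}$ and the cut-offs $\chi_b=\chi(R/b)$.

\begin{definition}
We write $f\in\OO(\mu,\nu)$ if, for every $K$ and every $\delta>0$, the following holds for all sufficiently large $m$ and small $t$:
\[
|\p_t^j\nabla^if|\leq d^{\mu-\delta}R^{\nu-i}\qquad(i+j\leq K).
\]
For functions of $t$ alone we write $\OO(\mu)$.
\end{definition}
For a given $m$, such an $f$ may have only finitely many derivatives. This is harmless, since we perform finitely many operations before fixing $m$. The indices add under multiplication, $\p_t$ preserves each class, and $\nabla$ lowers $\nu$ by one. Powers of $\beta$ and $L$ are absorbed. For $e\geq0$,
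\begin{equation}\label{incl}
\begin{aligned}
\OO(\mu+e,\nu-e)&\subset\OO(\mu,\nu)&&\text{everywhere},\\
\OO(\mu,\nu+e)&\subset\OO(\mu+\kappa e,\nu)&&\text{where }R\leq C\rho,\\
\OO(\mu,\nu-e)&\subset\OO(\mu-\kappa e,\nu)&&\text{where }R\geq c\rho .
\end{aligned}
\end{equation}

A moving surface is \emph{regular} if the signed distance to each local sheet belongs to $\OO(0,1)$ in a collar of width $cR$. Both $\CC_a$ and $S_t$ are regular. Also $u_0\in\OO(0,1)$, because $u_0=\dot d\,e_3$ at the south pole. Functions on a regular surface are extended constantly along normals. Functions in the enclosed domain are extended to the collar by a reflection of high order. Taylor's formula gives the following principle.
\begin{itemize}
\item[(P)] Let $\Gamma'$ be a normal graph over a regular surface $\Gamma$, with height in $\OO(\gamma,1)$. Then $\Gamma'$ is regular and the normals differ by $\OO(\gamma,0)$. For $f\in\OO(\mu,\nu)$, the restrictions of $f$ to $\Gamma$ and $\Gamma'$ differ by $\OO(\mu+\gamma,\nu)$, and $J'f-Jf\in\OO(\mu+\gamma,\nu-2)$.
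\end{itemize}
We identify functions on two such surfaces by normal projection.

\subsection{An Overview of the Strategy}
The drop $B_t$ and its mirror image $B_t'$ are at distance $2d$. A catenoid fits between them when its radius is about $d/L$. Its own time scale $a^{3/2}$ is far shorter than $t$, so it stays in equilibrium, and it acts on each drop as a point force $2\pi a$.

\textbf{Step 1: The equation for the radius.} We solve the linearized equation on $S_t$ with this force, smoothed at the scale $\rho$, together with the matching condition for $a$. The coupling is repulsive and logarithmically weak, so an energy estimate suffices.

\textbf{Step 2: Improving the residual.} We alternate a static correction on the catenoid with a dynamic correction on $S_t$. Each round gains a factor $d^\gamma$. It also loses powers of $t$, but these are negligible when $m$ is large.

\textbf{Step 3: The exact solution.} Around the approximate solution there is one mode that grows at the rate $a^{-3/2}$, and we remove it by shooting. All other modes grow at most like $\exp(C\int\beta\,dt)$, which is a power of $d$ \emph{independent of $m$}. A residual of size $d^{2N}$ with $N$ large beats this growth.

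\section{The Approximate Solution}\label{sec3}
The goal of this section is the following statement. Admissible surfaces are defined in Subsection \ref{sec-adm}.

\begin{theorem}\label{approx}
For every $N$ there is an admissible surface whose residual belongs to $\OO(N,0)$, modulo functions of $t$.
\end{theorem}

\subsection{The Outer Problem with a Point Force}
Fix a smooth radial function $\Pi\geq0$ on $\R^2$, supported in $r<\frac14$, with integral $1$. Let $G$ be the radial solution of $\Delta G=2\pi\Pi$ with $G=\log r$ for $r\geq\frac14$, and put $c_1=\int\Pi G$. Regard $\Pi_\rho=\rho^{-2}\Pi(r/\rho)$ as a function on the lower part of $S_t$, and set
\[
\ell(\zeta)=\int_{S_t}\Pi_\rho\zeta\,dS,\qquad \Lambda(a)=a\Big(\log\frac{2\rho}a+c_1\Big).
\]

\begin{lemma}\label{outer}
If $\kappa$ is small enough, the following hold.
\begin{itemize}
\item[a.] There are $a(t)$ satisfying \eqref{abounds} and an axisymmetric $\zeta_0\in\OO(1,0)$ of mean zero on $S_t$ such that
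\[
\LL_0\zeta_0=2\pi a\Pi_\rho,\qquad \Lambda(a)=d-\ell(\zeta_0).
\]
For $\rho/2\leq R\leq9\rho$ we have $\zeta_0=d-a\log(2r/a)+\OO(1+\gamma,0)$.
\item[b.] Let $\mu\geq1$, and let $f\in\OO(\mu,-2)$ be axisymmetric on $S_t$ and vanish for $R\leq\frac52\rho$. There are $\alpha\in\OO(\mu)$ and an axisymmetric $\hat\zeta\in\OO(\mu,0)$ of mean zero such that
\[
\LL_0\hat\zeta=f+2\pi\alpha\Pi_\rho,\qquad \Lambda'(a)\alpha=-\ell(\hat\zeta).
\]
For $\rho/2\leq R\leq2\rho$ we have $\hat\zeta=\alpha\big(1-\log(2r/a)\big)+\OO(\mu+\gamma,0)$.
\end{itemize}
With $\mu=1$ in case (a), the associated potentials $\theta_0,\hat\theta$ belong to $\OO(\mu,0)$, and the equations hold modulo a function of $t$ in $\OO(\mu)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Abstract form.} Pull everything back to $S_0$ by the flow of $u_0$, and take the density $\xi=\zeta\,dS$ as the unknown. It lies in the fixed space of axisymmetric $H^1$ densities of mean zero, with norm $\|\cdot\|$ and dual norm $\|\cdot\|_*$. Let $\sK(\theta)$ be the Dirichlet integral of the harmonic extension of $\theta$, let $\sM=\sK^{-1}$ be the dual form, and let $\sQ_0$ be the quadratic form of $J_0+\tau_0$. We use the same letters for the associated operators. By \eqref{kin},
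\[
\LL_0\zeta=\p_t(\sM\dot\xi)+\sQ_0\xi.
\]
The time derivatives of $\sM$ of any fixed order are bounded by $C\sM$, and those of $\sQ_0$ by $C\|\cdot\|^2$. Also $\sQ_0+C_2\sM\geq c\|\cdot\|^2$ for some constant $C_2$.

A function bounded by $\rho^{-2}$, supported in $r\leq\rho$ and with integral $\iota$, has $H^{-1}$-norm at most $C(1+|\iota|\log^{1/2}\frac1\rho)$. The $j$-th time derivative of $\Pi_\rho$ is bounded by $C_j\beta^j\rho^{-2}$ and has bounded integral. Hence
\begin{equation}\label{ell}
\|\ell\|_*\leq C(\kappa L)^{1/2},\qquad \|\p_t^j\ell\|_*\leq C_j\beta^j\quad(j\geq1).
\end{equation}
For $y\approx d$, let $\mathsf a(t,y)\approx d/L$ be the small solution of $\Lambda(\mathsf a)=y$. With $b=\ell(\xi)$, both problems take the form
\begin{equation}\label{abstract}
\p_t(\sM\dot\xi)+\sQ_0\xi+g(t,b)\ell=F.
\end{equation}
In case (a), $g=2\pi(\mathsf a(t,d)-\mathsf a(t,d-b))$ for $|b|\leq d/2$, and $F=2\pi\mathsf a(t,d)\ell$. In case (b), $g=2\pi b/\Lambda'(a)$ and $F=f$. Since $\Lambda'=\log(2\rho/a)+c_1-1$, in both cases $g(t,0)=0$ and
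\begin{equation}\label{gb}
0<g_b\leq C/L,\qquad |\p_t^i\p_b^lg_b|\leq C_{i,l}\,\beta^id^{-l}L^{-2}\quad(i+l\geq1).
\end{equation}
Put $\varsigma=dL^{-1/2}$ in case (a) and $\varsigma=d^{\mu-\delta}$ in case (b). Then
\begin{equation}\label{Fb}
\|\p_t^jF\|_*\leq C_j\kappa^{1/2}\beta^j\varsigma .
\end{equation}
In case (b) this follows from $L^e\subset H^{-1}$ with $e>1$ close to $1$.

\textbf{Step 2: The energy estimate.} Multiply $F$ by $1-\chi(t/t_0)$, which preserves \eqref{Fb}, and solve a Galerkin approximation of \eqref{abstract} with zero data at $t_0$. Write $\xi_j=\p_t^j\xi$ and $e_j^2=\|\xi_j\|^2+\sM(\xi_{j+1})$. Fix $K\geq1$ and assume that, up to some time,
\begin{equation}\label{boot0}
e_j\leq A_j\kappa^{1/2}\beta^j\varsigma\qquad(j\leq K).
\end{equation}
In case (a), \eqref{ell} gives $|\p_t^jb|\leq(CA_j\kappa+o(1))\beta^jd$. The constant $A_0$ will be absolute, and we fix $\kappa$ so small that $|b|\leq d/4$.

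Let $\sB=g_b\,\ell\otimes\ell\geq0$ and
\[
\RR_j=(\sQ_0+\sB)\xi_j-\p_t^j(\sQ_0\xi+g\ell).
\]
For $j\geq1$ this expression contains only $\xi_0,\dots,\xi_{j-1}$. Each term that comes from $g\ell$ contains a derivative of $\ell$ or of $g_b$. By \eqref{ell}--\eqref{gb} it therefore gains a factor $L^{-1/2}$, and the same is true of $\RR_0=(g_bb-g)\ell$. A derivative of $\sQ_0$ gains a factor $\beta^{-1}$. Thus
\[
\|\dot\sB\|=o(\beta),\qquad \|\RR_j\|_*=o(\beta^j\varsigma)\quad(j\leq K+1).
\]
Since $\dot\RR_j=\RR_{j+1}+(\dot\sQ_0+\dot\sB)\xi_j$, we also have $\|\dot\RR_j\|_*=o(\beta^{j+1}\varsigma)$ for $j\leq K$. Differentiating \eqref{abstract} $j$ times gives
\[
\sM\xi_{j+2}+(\sQ_0+C_2\sM+\sB)\xi_j=\p_t^jF+\RR_j+\RR_j',
\]
where $|\langle\RR_j',\xi_{j+1}\rangle|\leq C_je_j\sum_{i\leq j}e_i$. Pair this with $\xi_{j+1}$, integrate in time, and integrate by parts in the term containing $\p_t^jF+\RR_j$. For large $m$ we have $\int_0^t\beta^{2j+1}\varsigma^2\leq C\beta^{2j}\varsigma^2$, and we obtain
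\[
e_j^2\leq(C_jA_j+o(1))\,\kappa\,\beta^{2j}\varsigma^2 .
\]
With $A_j=4C_j$ this improves \eqref{boot0}. So \eqref{boot0} holds on $[t_0,T]$, uniformly in $t_0$ and in the Galerkin dimension. A limit solves \eqref{abstract} on $(0,T]$ with the same bounds. In case (a), the function $a=\mathsf a(t,d-b)$ satisfies \eqref{abounds}.

\textbf{Step 3: Regularity in space.} All $D_t^j\zeta$ are bounded by $d^{\mu-\delta}$ in $H^1(S_t)$, and hence in $L^e$ for every finite $e$. So their $L^2$ averages over balls of radius $cR$ obey the same bound, with a slightly larger $\delta$. Normalize $\theta$ to have mean zero on $S_t$. By \eqref{kin}, all $D_t^j\theta$ obey this bound in $H^{5/2}(B_t)\subset L^\infty$. The function of $t$ in the equation is then estimated by integrating over $S_t$.

Now work on balls of radius $cR$, rescaled to unit size. If all $D_t^j\zeta$ are controlled in $H^i$, the Neumann problem \eqref{kin} controls all $D_t^j\theta$ in $H^{i+3/2}$. The equation, read as an elliptic equation for $J_0\zeta$, then controls all $D_t^j\zeta$ in $H^{i+2}$. Commutators with $D_t$ contain fewer time derivatives and are handled by induction on $j$. Since $u_0\in\OO(0,1)$, we conclude that $\zeta,\theta\in\OO(\mu,0)$.

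\textbf{Step 4: Matching.} For $R\leq9\rho$ we have $\LL_0\zeta_0=-\Delta_{x'}\zeta_0+\OO(1,0)$. Put $G_\rho=\log\rho+G(\cdot/\rho)$. The radial function $\zeta_0+aG_\rho$ has Laplacian in $\OO(1,0)$, so it equals a function of $t$ plus $\OO(1+2\kappa,0)$. We determine that function by applying $\ell$, and find that for $R\geq\rho/2$
\[
\zeta_0=\ell(\zeta_0)+a\Big(\log\frac\rho r+c_1\Big)+\OO(1+\gamma,0)=d-a\log\frac{2r}a+\OO(1+\gamma,0).
\]
The same argument for $R\leq2\rho$, with $\alpha$ in place of $a$ and $\ell(\hat\zeta)=-\alpha\Lambda'(a)$, gives the formula in (b).
\end{proof}

\subsection{Admissible Surfaces}\label{sec-adm}
Let $\Gamma^{\rm out}$ be the normal graph of $\zeta_0$ over $S_t$, and let $\Gamma^{\rm in}$ be the graph
\[
x_3=a\arccosh(r/a)+\big(1-\chi(r/2a)\big)(h_0-d),\qquad a\leq r\leq9\rho .
\]
For $\rho/2\leq R\leq8\rho$, the height of $\Gamma^{\rm out}$ is $h_0-\zeta_0+\OO(1+\gamma,0)$. By Lemma \ref{outer}(a), the two heights differ there by $\OO(1+\gamma,0)$. Patch them with $\chi_\rho$ and reflect in $\{x_3=0\}$. This gives a symmetric embedded sphere $\Gamma^\circ$.

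Fix a symmetric bump function $\psi$ supported near the two poles of $\Gamma^\circ$. For symmetric $\eta\in\OO(1+\gamma,0)$, let $\Gamma[\eta]$ be the normal graph of $\eta+c_\eta(t)\psi$ over $\Gamma^\circ$, where $c_\eta$ is chosen so that the enclosed volume is $2|B_0|$. Since $\zeta_0$ has mean zero, $c_\eta\in\OO(1+\gamma)$. We call the surfaces $\Gamma[\eta]$ \emph{admissible}.

An admissible surface $\Gamma$ is regular, and (P) applies to it in two ways. For $R\leq8\rho$ it is a normal graph over $\CC_a$ with height in $\OO(\gamma,1)$. For $R\geq\rho$, its upper half is a normal graph over $S_t$ with height $\zeta_0+\OO(1+\gamma,0)\subset\OO(\gamma,1)$. By symmetry we state all estimates in $\{x_3\geq0\}$.

\subsection{Elliptic Estimates for the Velocity}
For an axisymmetric function $\Psi$ put
\[
\VV\Psi=-(\p_3\Psi)\,x'+(2\Psi+r\p_r\Psi)e_3 .
\]
This field is divergence free, with Stokes stream function $r^2\Psi$. Its curl is azimuthal and equals $-r\Delta_5\Psi$, where $\Delta_5=\p_r^2+3r^{-1}\p_r+\p_3^2$ is the Laplacian of $\R^4\times\R$. Hence a symmetric harmonic gradient $w$ in $\DD_t$ equals $\VV\Psi$, where $\Psi$ is odd in $x_3$ and harmonic in the five-dimensional solid of revolution with the same meridian. Its boundary values are
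\begin{equation}\label{flux}
\Psi(x)=-\frac1{2\pi r^2}\int_{\Gamma(x)}w\cdot n\,dS,
\end{equation}
where $\Gamma(x)$ is the part of $\Gamma^+$ between the waist and the parallel through $x$. The same holds in $B_t$, with the south pole in place of the waist.

\begin{lemma}\label{neumann}
Let $\Gamma$ be admissible and $\nu\in\{0,-\frac12\}$. Let $w=\VV\Psi$ be as above. Let $\tilde\Psi$ be axisymmetric in $\DD_t^+$ and vanish for $R\leq2a$. If
\[
\Delta_5\tilde\Psi\in\OO(\mu,\nu-2)\quad\text{in }\DD_t^+,\qquad (w-\VV\tilde\Psi)\cdot n\in\OO(\mu,\nu)\quad\text{on }\Gamma^+,
\]
then $\Psi-\tilde\Psi$ and $w-\VV\tilde\Psi$ belong to $\OO(\mu,\nu)$. The same holds in $B_t$ with $\tilde\Psi=0$.
\end{lemma}
\begin{proof}
Extend $\tilde\Psi$ oddly. Formula \eqref{flux} applies to $\Psi-\tilde\Psi$ and shows that its boundary values lie in $\OO(\mu,\nu)$. Near the top pole we integrate over the complementary cap, which is allowed because the total flux vanishes. For $-3<\nu'<0$,
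\[
\Delta_5R^{\nu'}=\nu'R^{\nu'-4}\big((\nu'+3)|x|^2+5a^2\big)\leq-c_{\nu'}R^{\nu'-2}.
\]
The maximum principle with $\nu'=\nu-\delta$ gives the pointwise bound. Schauder estimates on balls of radius $cR$ give the spatial derivatives.

The field $\p_t+Vn\cdot\nabla$ is tangent to the moving boundary, and $Vn\in\OO(0,1)$. Applying it $j$ times to the boundary condition expresses the boundary values of $\p_t^j(\Psi-\tilde\Psi)$ through the data and terms with fewer time derivatives. We conclude by induction on $j$.
\end{proof}

\begin{lemma}\label{compare}
Let $\Gamma$ be admissible, and normalize $\phi$ so that $\phi-\phi_0-\theta_0$ vanishes at the top pole.
\begin{itemize}
\item[a.] In $\DD_t^+$, the functions $u-u_0$, $P-P_0$ and $\nabla(P-P_0)$ belong to $\OO(1,0)$. In particular $u\in\OO(0,1)$.
\item[b.] For $R\geq\rho$ we have $P-P_0-(\p_t+u_0\cdot\nabla)\theta_0\in\OO(1+\gamma,0)$.
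\item[c.] Let $\zeta$ on $\Gamma$ be symmetric and $\hat\zeta$ on $S_t$ be axisymmetric, both of mean zero and in $\OO(\mu,0)$. Assume that $\zeta-\hat\zeta\in\OO(\mu+\gamma,0)$ for $R\geq6\rho$. Then, with suitable normalizations, $I\zeta$ and $I_0\hat\zeta$ belong to $\OO(\mu,0)$, and $I\zeta-I_0\hat\zeta\in\OO(\mu+\gamma,-2)$ for $R\geq\rho$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $u_0=\VV\Psi_0$, so that $\Psi_0\in\OO(0,1)$. Every point of $\DD_t^+$ is within distance $d^{1-\delta}$ of $B_t$, so identities between the smooth outer fields persist in $\DD_t^+$ up to high powers of $d$. Take $\tilde\Psi=(1-\chi_{2a})\Psi_0$. For $R\leq Ca$ the classes $\OO(0,1)$ and $\OO(1,0)$ coincide. Elsewhere $\Gamma^+$ is a graph over $S_t$ with height in $\OO(1,0)$, so that $V-u_0\cdot n\in\OO(1,0)$. Lemma \ref{neumann} with $\nu=0$ gives $u-u_0\in\OO(1,0)$. The other claims follow from
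\[
P-P_0=\p_t(\phi-\phi_0)+\tfrac12(u+u_0)\cdot(u-u_0).
\]

(b) Write $\nabla\theta_0=\VV\Psi_1$. By Lemma \ref{neumann} in $B_t$, $\Psi_1\in\OO(1,0)$. Take
\[
\tilde\Psi=(1-\chi_{2a})\Psi_0+(1-\chi_\rho)\Psi_1,\qquad \nu=-\tfrac12 .
\]
For $R\leq2\rho$, the errors of class $\OO(1,0)$ and $\OO(1,-2)$ lie in $\OO(1+\gamma,-\frac12)$ and $\OO(1+\gamma,-\frac52)$, by \eqref{incl}. For $R\geq2\rho$, (P) gives $\Delta_5\Psi_1\in\OO(1+\gamma,-2)$. There, expanding the kinematic condition and using \eqref{kin} for $(\zeta_0,\theta_0)$,
\[
V-(u_0+\nabla\theta_0)\cdot n\in\OO(1+\gamma,0)+\OO(2,-1)\subset\OO(1+\gamma,0).
\]
Hence $u-u_0-\nabla\theta_0\in\OO(1+\gamma,-\frac12)$ for $R\geq\rho$. Integrating from the top pole gives $\phi-\phi_0-\theta_0\in\OO(1+\gamma,0)$ there. The quantity in (b) equals $(\p_t+u_0\cdot\nabla)(\phi-\phi_0-\theta_0)+\frac12|u-u_0|^2$, and the claim follows.

(c) By (a), $\KK\zeta$ and $\KK_0\hat\zeta$ lie in $\OO(\mu,0)$. So do the potentials $\theta$, $\hat\theta$ and their gradients, by Lemma \ref{neumann}. For $R\geq6\rho$, (a) and (P) give $\KK\zeta-\KK_0\hat\zeta\in\OO(\mu+\gamma,0)$ and $\tau-\tau_0\in\OO(\gamma,0)$. Write $\nabla\hat\theta=\VV\hat\Psi$, and argue as in (b) with $\tilde\Psi=(1-\chi_\rho)\hat\Psi$. This gives $\theta-\hat\theta\in\OO(\mu+\gamma,0)$ for $R\geq\rho$, which proves the claim for $R\geq6\rho$. For $R\leq6\rho$ we have $\OO(\mu,0)\subset\OO(\mu+\gamma,-2)$.
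\end{proof}

\subsection{The First Residual}
\begin{lemma}\label{first}
The residual of $\Gamma[0]$ lies in $\OO(1+\gamma,-2)$, modulo functions of $t$.
\end{lemma}
\begin{proof}
Recall that $\EE_0$ is a function of $t$. For $R\geq\rho$, we expand the mean curvature and use Lemma \ref{compare}(b):
\[
\EE=\EE_0+\LL_0\zeta_0+\OO(1+\gamma,-2)+\OO(2,-3).
\]
The last term is absorbed by \eqref{incl}. In this region $\Pi_\rho=0$, so $\LL_0\zeta_0$ is a function of $t$ in $\OO(1)$.

For $R\leq8\rho$, terms of class $\OO(1,0)$, including this function of $t$, lie in $\OO(1+\gamma,-2)$. By Lemma \ref{compare}(a) it suffices to show that $\HH(\Gamma^{\rm in})-\HH_0(r)\in\OO(1+\gamma,-2)$. For $r\leq4a$ both terms are in $\OO(0,0)\subset\OO(2,-2)$.

For $r\geq4a$, put $\mathbf A(X)=X/\sqrt{1+|X|^2}$, and
\[
X_1=\nabla\big(a\arccosh(r/a)\big)\in\OO(1,-1),\qquad X_2=\nabla h_0\in\OO(0,1).
\]
Since the catenoid is minimal, the difference equals $\dv\big(\mathbf A(X_1+X_2)-\mathbf A(X_1)-\mathbf A(X_2)\big)$. As $\mathbf A$ is odd, the bracket is a sum of smooth multiples of $X_1\otimes X_1\otimes X_2$ and $X_1\otimes X_2\otimes X_2$. Its divergence is in $\OO(2,-2)+\OO(1,0)$, which suffices.
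\end{proof}

\subsection{Proof of Theorem \ref{approx}}
We identify all admissible surfaces with $\Gamma^\circ$. The theorem follows from Lemma \ref{first} and finitely many applications of the next lemma, with $-f$ equal to the current residual.

\begin{lemma}
Let $\mu\geq1+\gamma$, and let $f\in\OO(\mu,-2)$ and $\eta\in\OO(1+\gamma,0)$ be symmetric. There is a symmetric $\zeta\in\OO(\mu,0)$ such that, modulo functions of $t$,
\[
\EE(\Gamma[\eta+\zeta])-\EE(\Gamma[\eta])=f+\OO(\mu+\gamma,-2).
\]
\end{lemma}
\begin{proof}
Solve $J_\CC\zeta_1=f$ for $R\leq7\rho$, with zero Cauchy data at $\up=0$. The homogeneous solutions of \eqref{cat} are $O(L)$, and $|\up|\leq CL$. So variation of constants gives an even solution $\zeta_1\in\OO(\mu,0)$.

The function $f_1=f-J_\CC(\chi_{3\rho}\zeta_1)$ lies in $\OO(\mu,-2)$ and vanishes for $R\leq3\rho$. Transfer it to $S_t$, let $\hat\zeta$ and $\alpha$ be given by Lemma \ref{outer}(b) with source $f_1$, and set
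\[
\zeta=\chi_{3\rho}\zeta_1+\chi_\rho\,\alpha Z+(1-\chi_\rho)\hat\zeta .
\]
Since $Z=1-\log(2r/a)+O(La^2/r^2)$, Lemma \ref{outer}(b) shows that
\begin{equation}\label{glue}
\zeta=\chi_{3\rho}\zeta_1+\hat\zeta+\OO(\mu+\gamma,0)\qquad\text{for }R\geq\rho .
\end{equation}
Since $\hat\zeta$ has mean zero, $\int_{\Gamma^\circ}\zeta\,dS\in\OO(\mu+\gamma)$.

Consider the admissible surfaces $\Gamma[\eta+\epsilon\zeta]$, $0\leq\epsilon\leq1$. The derivative in $\epsilon$ of the volume correction is in $\OO(\mu+\gamma)$. So the variation $Y$ has normal part $\zeta_\epsilon=\zeta+\OO(\mu+\gamma,0)$, which has mean zero, and $Y^\top\in\OO(\mu+1+\gamma,-1)$. As $\nabla_\Gamma\EE\in\OO(0,-2)$, we have $Y^\top\cdot\nabla_\Gamma\EE\in\OO(\mu+\gamma,-2)$.

It remains to compute $\LL\zeta_\epsilon$ modulo $\OO(\mu+\gamma,-2)$. For $R\leq\rho$, the term $I\zeta_\epsilon$ is negligible by Lemma \ref{compare}(c), and (P) gives $J\zeta_\epsilon=J_\CC(\zeta_1+\alpha Z)=f$. For $R\geq\rho$, we use \eqref{glue}, (P) and Lemma \ref{compare}(c):
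\[
\LL\zeta_\epsilon=J_\CC(\chi_{3\rho}\zeta_1)+\LL_0\hat\zeta=f+c(t),\qquad c\in\OO(\mu).
\]
The term $c(t)$ is negligible for $R\leq\rho$, so this formula holds everywhere. All estimates are uniform in $\epsilon$, and we integrate over $[0,1]$.
\end{proof}

\subsection{Bounds without Loss}
The classes $\OO$ lose a factor $d^{-\delta}$. This cannot be afforded in a Gr\"onwall exponent, so we need the following sharper bounds.

\begin{lemma}\label{sharp}
On an admissible surface and in the domain it bounds, for fixed $j$, large $m$ and small $t$,
\begin{gather}
|\nabla_\Gamma^j\Theta|\leq C_jR^{-j}(aR^{-2}+1),\qquad |\tau|+R|\nabla_\Gamma\tau|\leq C,\label{s1}\\
|\nabla^ju|\leq C_jR^{-j}\big(\beta a^{1/2}R^{1/2}+R\big).\label{s2}
\end{gather}
In particular $|\nabla u|\leq C\beta$. The constants are the same for all admissible surfaces.
\end{lemma}
\begin{proof}
A change of height in $\OO(1+\gamma,0)$ changes $\Theta$ by $o(aR^{-2})$ and $V$ by $o(a)$, together with their scaled derivatives. For $R\leq8\rho$ we may therefore compute on $\Gamma^{\rm in}$. This is the catenoid displaced by $O(R^2)$, and by \eqref{abounds} its normal speed is $O(\beta a\log(2R/a)+R^2)$. For $R\geq\rho$ we have $d^{1-\delta}\leq R^2$, so $\Theta=O(1)$ and $V=O(R^2)$. This proves the bound on $\Theta$. The bound on $\tau$ follows from it and from Lemma \ref{compare}(a).

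By \eqref{flux}, the boundary values of the function $\Psi$ with $u=\VV\Psi$, and their scaled derivatives, are bounded by $C(\beta a^{1/2}R^{1/2}+R^2)$. On $\Gamma^+$ we have $R^2\leq C(x_3+a^2)$, because $h_0-d\approx r^2$. Also $\Psi=0$ on $\{x_3=0\}$. Since $|\nabla R|\leq1$ and $\Delta_5R\leq5/R$, the function $(x_3+R/20)^{1/2}$ is superharmonic in $\{x_3>0\}$. The maximum principle in $\DD_t^+$ gives
\[
|\Psi|\leq C\big(\beta a^{1/2}(x_3+R/20)^{1/2}+x_3+a^2\big)\leq C\big(\beta a^{1/2}R^{1/2}+R\big).
\]
By \eqref{s1}, Schauder estimates on balls of radius $cR$ have uniform constants. They give \eqref{s2}.
\end{proof}

\section{The Exact Solution}\label{sec4}
We choose the parameters in the following order. First fix $k=3j_0+3\geq\max(60,s+2)$ with $j_0$ an integer. Then fix $N$ large in terms of $k$. In this section $C$ and $c$ depend on $k$ but not on $N$, and \emph{polynomially bounded} means bounded by $d^{-C}$. Finally, take $m$ large and $T$ small.

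Theorem \ref{approx} gives a moving surface $\Sigma_t=\p\Omega_t$, with potential $\Phi$ and velocity $v=\nabla\Phi$, such that
\begin{equation}\label{res}
\|\EE-c(t)\|_{C^{k+10}(\Sigma_t)}\leq d^{2N}.
\end{equation}
It satisfies Lemma \ref{sharp} and has a tubular neighborhood of width $ca$. Its derivatives and those of $\Phi$, up to order $k+20$ in space and time, are polynomially bounded. We may assume that it is $C^\infty$ on $(0,T]$. Indeed, we can approximate it symmetrically, with an error that vanishes rapidly as $t\to0$, and then readjust the volume. This preserves the finitely many estimates that we use. We extend $\Phi$ across $\Sigma_t$ by a reflection of high order.

We describe a nearby symmetric flow $(\Gamma_t,\phi)$ by two functions on $\Sigma_t$:
\[
\Gamma_t=\{x+\zeta n:x\in\Sigma_t\},\qquad \theta(x)=(\phi-\Phi)(x+\zeta n).
\]
We normalize $\theta$ to have mean zero, and put $\YY=\|\zeta\|_{H^{k+1}(\Sigma_t)}+\|\theta\|_{H^{k+1/2}(\Sigma_t)}$.

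\begin{theorem}\label{exact}
There is a symmetric solution of \eqref{euler} on $(0,T]$ with $\YY\leq d^{cN}$.
\end{theorem}

\subsection{The Unstable Mode}
In this subsection and the next, all functions are symmetric, and $D_t$, $\KK$, $J$, $\tau$, $\NN$ refer to the approximate flow. Let $\sK(\theta)$ be the Dirichlet integral of the harmonic extension of $\theta$ to $\Omega_t$. For $\zeta$ of mean zero let $\sM(\zeta)=\sup_\theta(\int\zeta\theta\,dS)^2/\sK(\theta)$ be the dual form. With a large constant $C_0$, put
\begin{gather*}
\sQ(\zeta)=\int_{\Sigma_t}|\nabla\zeta|^2+(C_0-|\Theta|^2)\zeta^2,\qquad \sQ_+(\zeta)=\int_{\Sigma_t}|\nabla\zeta|^2+W\zeta^2,\\
W=aR^{-3}+L^{-2}R^{-2}+R^{-1}.
\end{gather*}
Time derivatives of these forms are taken in the Lagrangian coordinates of $v$, with $\theta$ and the density $\zeta\,dS$ held fixed.

\begin{lemma}\label{forms}
We have $|\sQ|\leq C\sQ_+$, and
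\begin{equation}\label{formdot}
|\dot\sK|\leq C\beta\sK,\qquad |\dot\sM|\leq C\beta\sM,\qquad |\dot\sQ|\leq C\beta\sQ_+ .
\end{equation}
On functions of mean zero, $\sQ$ has exactly one negative eigenvalue $-\lambda^2$ relative to $\sM$, and $\lambda\approx a^{-3/2}$. Let $e$ be the eigenfunction with $\sM(e)=1$. Then $\sQ\geq c\sQ_+$ on the $\sM$-orthogonal complement of $e$, and
\begin{equation}\label{edot}
\sQ_+(e)\leq C\lambda^2,\qquad |\dot\lambda|\leq C\beta\lambda,\qquad \sQ_+(\dot e)+\lambda^2\sM(\dot e)\leq C\beta^2\lambda^2 .
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1: Time derivatives.} By Lemma \ref{sharp} and $L\leq\beta$,
\[
|\Theta|\leq CW^{1/2},\qquad |\nabla v|\leq C\beta,\qquad |\nabla^2v|\leq C\beta W^{1/2}.
\]
The derivative of $\sK$ is $-2\int_{\Omega_t}\nabla v:\nabla\theta\otimes\nabla\theta$. This gives the first two bounds in \eqref{formdot}. The third follows from $D_t\zeta=-\zeta\dv_\Sigma v$ and $|D_t\Theta|\leq C(|\nabla^2v|+|\Theta||\nabla v|)$. We also note that extending a function $f$ into a collar of width $cR$ gives
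\begin{equation}\label{ext}
\sK(f)\leq C\int_{\Sigma_t}R|\nabla f|^2+R^{-1}f^2 .
\end{equation}

\textbf{Step 2: Coercivity in codimension one.} Let $\up\geq0$ be the conformal coordinate on $\Sigma_t^+$, defined by $d\up=ds/r$ with $s$ the arclength from the waist. On $\Sigma_t^+$ we have $\int|\nabla\zeta|^2=2\pi\int\zeta_\up^2\,d\up$ and $dS=2\pi r^2d\up$. For $R\leq\rho$ we have $r=(1+o(1))a\cosh\up$. For $R\leq\frac12$ we have $r\approx R\approx ae^\up$ and $\up\leq CL$. The inequality
\begin{equation}\label{oned}
|\zeta(\up)-\zeta(\up')|^2\leq|\up-\up'|\int_0^\infty\zeta_\up^2\,d\up
\end{equation}
then yields the Hardy inequalities
\begin{equation}\label{hardy}
\sQ_+(\zeta)\leq C\Big(\|\zeta\|_{H^1}^2+\zeta(\tfrac12)^2\Big)\leq C\Big(\|\zeta\|_{H^1}^2+\int aR^{-3}\zeta^2\Big).
\end{equation}
As in the proof of Lemma \ref{sharp}, $|\Theta|^2\leq2.1\,r^{-2}\sech^2\up+C$. Moreover
\[
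2.1\int_0^\infty|\up-\tfrac12|\sech^2\up\,d\up\leq2.1\Big(\frac18+\log(1+e^{-1})\Big)<0.93 .
\]
For $C_0$ large, \eqref{oned} and \eqref{hardy} therefore show that
\begin{equation}\label{coer}
\sQ(\zeta)\geq c\sQ_+(\zeta)\qquad\text{if }\zeta(\tfrac12)=0 .
\end{equation}

\textbf{Step 3: The size of $\lambda$.} For $\zeta$ of mean zero, \eqref{ext} gives
\[
\int aR^{-3}\zeta^2\leq\sM(\zeta)^{1/2}\sK(aR^{-3}\zeta)^{1/2}\leq Ca^{-3/2}\sM(\zeta)^{1/2}\sQ_+(\zeta)^{1/2}.
\]
With \eqref{hardy}, this implies $\sQ_+\leq C\sQ+Ca^{-3}\sM$.

On the other hand, $\int(\zeta_\up^2-2\sech^2\up\,\zeta^2)\,d\up<0$ for a long plateau function. We make its mean zero by subtracting a tiny multiple of a bump placed much farther out. This gives a function $\zeta_*$ supported in $R\leq Ca$ with $\sQ(\zeta_*)\leq-c$. The trace and Poincar\'e inequalities at the scale $a$ give $\sM(\zeta_*)\leq Ca^3$. Hence the lowest eigenvalue satisfies $\lambda\approx a^{-3/2}$, and $\sQ_+(e)\leq C\lambda^2$. By \eqref{coer} it is the only negative eigenvalue, and $e(\frac12)\neq0$.

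If $\sM(\zeta,e)=0$, choose $y$ so that $\zeta-ye$ vanishes at $\up=\frac12$. Then
\[
\sQ(\zeta)=\sQ(\zeta-ye)+y^2\lambda^2\geq c\sQ_+(\zeta-ye)+c\sQ_+(ye)\geq c\sQ_+(\zeta).
\]

\textbf{Step 4: The derivative of $e$.} The eigenvalue is simple, so $\lambda$ and $e$ are smooth in $t$. Differentiating $(\sQ+\lambda^2\sM)e=0$ gives
\[
(\sQ+\lambda^2\sM)\dot e=-(\dot\sQ+\lambda^2\dot\sM)e-2\lambda\dot\lambda\,\sM e .
\]
Pairing with $e$ bounds $\dot\lambda$. Pairing with the part of $\dot e$ orthogonal to $e$ bounds that part. The remaining part is bounded because $\sM(\dot e,e)=-\frac12\dot\sM(e)=O(\beta)$.
\end{proof}

\subsection{The Low-order Estimate}
Put $\|w\|^2=\sQ_+(\zeta)+\sK(\theta)$. Consider a smooth symmetric solution on an interval starting at $t_0>0$, such that $\zeta(t_0)$ has mean zero and
\begin{equation}\label{boot}
\|w\|\leq d^N,\qquad \YY\leq1 .
\end{equation}
Since $k\geq60$ and $N$ is large, interpolation gives
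\begin{equation}\label{small}
\|\zeta\|_{C^8}+\|\theta\|_{C^8}\leq d^{3N/4}.
\end{equation}
Let $\bar\zeta$ be the mean of $\zeta$ and $\zeta'=\zeta-\bar\zeta$. Define
\[
E=\sK(\theta)+\sQ(\zeta'),\qquad y_1=\int\theta e\,dS,\qquad y_2=-\lambda^{-1}\sQ(\zeta',e),\qquad y_\pm=y_1\pm y_2 .
\]

\begin{lemma}\label{low}
Under \eqref{boot},
\[
|\dot E|\leq C\beta d^{2N},\qquad |\dot y_\pm\mp\lambda y_\pm|\leq C\beta d^N,\qquad \|w\|^2\leq C\big(E+y_+^2+y_-^2+d^{2N+1}\big).
\]
\end{lemma}
\begin{proof}
Call a term \emph{quadratic} if its $C^2$-norm is at most $d^{3N/2-C}$. Pull $\phi-\Phi$ back to $\Omega_t$ by a diffeomorphism that extends $x\mapsto x+\zeta n$. By \eqref{small}, the result is harmonic up to quadratic terms. By Schauder estimates, whose constants are polynomially bounded, it equals the harmonic extension of $\theta$ up to such terms.

The exact flow transports the equation $\operatorname{dist}_{\Sigma_t}-\zeta=0$ of $\Gamma_t$. Also, the exact material derivative of $\phi-\Phi$ is the difference of the two functions $P$, plus $\frac12|u-v|^2$. Expanding these two identities and using \eqref{res}, we get
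\begin{equation}\label{pert}
\KK\zeta=\NN\theta+\RR_1,\qquad D_t\theta+(J+\tau)\zeta=\RR_2+c(t),
\end{equation}
with $\|\RR_i\|_{C^1}\leq d^{5N/4}$. Integrating the first equation over $\Sigma_t$ shows that $\bar\zeta$ and its time derivative are at most $d^{5N/4-C}$. By \eqref{s1} and \eqref{ext}, $\sK((\tau-C_0)\zeta)\leq C\sQ_+(\zeta)$. In Lagrangian coordinates, with $\xi=\zeta'dS$, the system \eqref{pert} therefore reads
\[
\dot\xi=\sK\theta+\RR_1',\qquad \dot\theta=-\sQ\xi+\RR_2',\qquad \sQ_+(\RR_1')+\sK(\RR_2')\leq Cd^{2N}.
\]
The principal terms cancel in $\dot E$, and \eqref{formdot} bounds the rest. From $\sQ e=-\lambda^2\sM e$ and \eqref{edot},
\[
\dot y_1=\lambda y_2+O(\beta d^N),\qquad \dot y_2=\lambda y_1+O(\beta d^N).
\]
Finally, write $\zeta'=\zeta^\perp+\lambda^{-1}y_2e$. Then $\sM(\zeta^\perp,e)=0$ and $\sQ(\zeta')=\sQ(\zeta^\perp)-y_2^2$, so the last estimate follows from Lemma \ref{forms}.
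\end{proof}

\subsection{The High-order Estimate}
\begin{lemma}\label{high}
Assume \eqref{boot}, and assume that $(\zeta,\theta)(t_0)$ is polynomially bounded in $H^{k+5}$. Then $\YY\leq d^{cN}$.
\end{lemma}
\begin{proof}
Here $D_t$, $\NN$, $\Theta$, $J$ and $\HH$ refer to the exact flow. By \eqref{boot}, $\Gamma_t$ is polynomially bounded in $H^{k+1}$ and $u$ in $H^k$. By \eqref{small}, $|\nabla u|\leq C\beta$.

\textbf{Step 1: Norms.} Let $h=d^{C_1}$ with $C_1$ large. After dilation by $h^{-1}$, the surface $\Gamma_t$ is a graph of $H^{k+1}$-norm at most $1$ in each ball of radius $10$ centered on it. The functions $(\nabla u)(h\,\cdot)$ and $(\nabla v)(h\,\cdot)$ have $H^{k-1}$-norm at most $C\beta$ on each unit ball.

Denote by $|\cdot|_\alpha$ and $\|\cdot\|_\alpha$ the Sobolev norms on the dilated surface and domain, multiplied by the power of $h$ that undoes the dilation in the top-order term. They agree with the usual norms up to polynomial factors. The trace, product and elliptic estimates for $H^{k+1}$ boundaries (see \cite{SZ1,CS17}) are local. In these norms they therefore hold with constants depending only on $k$, except that the $L^2$ term on the right of an elliptic estimate has a polynomial coefficient. Multiplication by $\nabla u$ or $\nabla v$ has norm at most $C\beta$.

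Call a quantity \emph{negligible} if it is at most $d^{cN}$. By interpolation:
\begin{itemize}
\item[(I)] A function that is polynomially bounded in $H^{\alpha+1/2}$, and at most $d^{N/2}$ in $L^2$, is negligible in $H^\alpha$.
\end{itemize}

\textbf{Step 2: The curvature equation.} For a vector field $X$ put
\[
\mathcal JX=-n\cdot\Delta_\Gamma X-2\Theta:\nabla_\Gamma X=J(X\cdot n)+X\cdot\nabla_\Gamma\HH .
\]
Then $D_t\HH=\mathcal Ju$. We have $D_tn=\nabla_\Gamma u*n$, $D_t\Theta=\nabla_\Gamma^2u*n+\Theta*\nabla_\Gamma u$, and
\begin{equation}\label{comm}
\begin{aligned}
[D_t,\Delta_\Gamma]f&=\nabla_\Gamma u*\nabla_\Gamma^2f+(\nabla_\Gamma^2u+\Theta*\nabla_\Gamma u)*\nabla_\Gamma f,\\
[D_t,\NN]f&=\p_nf_1+\nabla u*\nabla\bar f,\qquad \Delta f_1=2\nabla u:\nabla^2\bar f,\quad f_1|_{\Gamma_t}=0,
\end{aligned}
\end{equation}
where $\bar f$ is the harmonic extension of $f$. Since $D_tu=-\nabla p$, it follows that
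\begin{equation}\label{curv}
D_t^2\HH=\Delta_\Gamma\p_np+|\Theta|^2\p_np-\nabla_\Gamma p\cdot\nabla_\Gamma\HH+\nabla_\Gamma u*\nabla_\Gamma^2u+\Theta*\nabla_\Gamma u*\nabla_\Gamma u .
\end{equation}
Here $\p_np=\NN\HH+\p_np_1$, with $\Delta p_1=-|\nabla u|^2$ and $p_1|_{\Gamma_t}=0$.

Let $H_0$ and $H_1$ be smooth extensions of the mean curvature of $\Sigma_t$ and of its material derivative along $v$. On $\Gamma_t$ put $F_0=\HH-H_0$, $F_1=D_t\HH-H_1$ and $A=-\Delta_\Gamma\NN$. Then
\begin{equation}\label{system}
D_tF_0=F_1+\RR_3,\qquad D_tF_1=-AF_0+\mathcal B+\RR_4,
\end{equation}
where $\RR_3=H_1-D_tH_0$ and
\[
\mathcal B=\nabla_\Gamma u*\nabla_\Gamma^2(u-v)+\Delta_\Gamma\p_np_2,\qquad \Delta p_2=-\nabla(u+v):\nabla(u-v),\quad p_2|_{\Gamma_t}=0 .
\]
The term $\RR_3$ is polynomially bounded in $H^{k-1/2}$. The term $\RR_4$ is the sum of
\begin{gather*}
-AH_0,\quad -D_tH_1,\quad \Delta_\Gamma\p_n(p_1-p_2),\quad |\Theta|^2\p_np,\quad -|\nabla_\Gamma\HH|^2,\\
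\nabla_\Gamma u*\nabla_\Gamma^2v,\quad \Theta*\nabla_\Gamma u*\nabla_\Gamma u .
\end{gather*}
Each of these is polynomially bounded in $H^{k-2}$; for the third, note that $\Delta(p_1-p_2)=-|\nabla v|^2$ is smooth.

The approximate flow satisfies \eqref{curv} with its own pressure, whose boundary values differ from its mean curvature by the residual \eqref{res}. By \eqref{small}, all terms of \eqref{system} other than $\RR_3,\RR_4$ are at most $d^{3N/4-C}$ in $L^2$, and hence so are $\RR_3$ and $\RR_4$. By (I), $|\RR_3|_{k-1}$ and $|\RR_4|_{k-5/2}$ are negligible.

In the same way, $D_t\HH=J(u\cdot n)+u\cdot\nabla_\Gamma\HH$ shows that $F_1+\Delta_\Gamma((u-v)\cdot n)$ is negligible in $H^{k-5/2}$. The gradient field $u-v$ has negligible divergence. The Neumann and Dirichlet estimates now give
\begin{equation}\label{top}
\|u-v\|_k\leq C|F_1|_{k-5/2}+d^{cN},\qquad |\mathcal B|_{k-5/2}\leq C\beta|F_1|_{k-5/2}+d^{cN}.
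\end{equation}

\textbf{Step 3: The energy.} Put
\[
E_k=\int_{\Gamma_t}A^{j_0}F_1\;\NN A^{j_0}F_1+|\nabla_\Gamma\NN A^{j_0}F_0|^2\,dS .
\]
Recall that $k=3j_0+3$. By ellipticity, $E_k\approx|F_0|_{k-1}^2+|F_1|_{k-5/2}^2$ up to negligible terms. By \eqref{comm}, the commutators $[D_t,\Delta_\Gamma]$ and $[D_t,\NN]$ have the same orders as $\Delta_\Gamma$ and $\NN$. On the spaces between $H^{1/2}$ and $H^{k-1}$ their norms are at most $C\beta$, up to $L^2$ terms, which are negligible here.

Differentiate $E_k$ and use \eqref{system}. With $f_i=\NN A^{j_0}F_i$, the principal terms are
\[
2\int\Delta_\Gamma f_0\,f_1+2\int\nabla_\Gamma f_0\cdot\nabla_\Gamma f_1=0 .
\]
Together with \eqref{top}, this gives
\[
\dot E_k\leq C\beta E_k+d^{cN}.
\]
By (I), $E_k(t_0)\leq d(t_0)^{cN}$. By \eqref{dbounds}, the Gr\"onwall factor from $t'$ to $t$ is at most $(d(t)/d(t'))^{2C}$. If $cN>2C$, we obtain $E_k\leq2d^{cN}$.

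Finally, $F_0$ controls $\zeta$ in $H^{k+1}$, because the mean curvature operator is elliptic. By \eqref{top}, $F_1$ controls $\theta$ in $H^{k+1/2}$. Both estimates hold up to polynomial factors and negligible terms. This proves the lemma, with a smaller $c$.
\end{proof}

\subsection{Proof of Theorem \ref{exact}}
Let $\epsilon_0$ be a small constant, to be fixed before $N$. For $t_0\in(0,T)$ and $|z|\leq\epsilon_0d(t_0)^N$, solve \eqref{euler} with the data
\[
\zeta(t_0)=\lambda^{-1}z\,e,\qquad \theta(t_0)=0 .
\]
The function $e$ solves $(J+C_0)e=-\lambda^2\NN^{-1}e+\text{const}$. So it is smooth and polynomially bounded in $H^{k+5}$. At $t_0$ we have $y_\pm=\pm z$ and $E\leq0$, and \eqref{boot} holds strictly.

Suppose that \eqref{boot} and $|y_+|\leq\epsilon_0d^N$ hold on $[t_0,t]$. Since $\lambda/\beta\to\infty$ as $t\to0$, Lemma \ref{low} shows that $|y_-|$ decreases whenever it equals $\epsilon_0d^N$. Hence $|y_-|\leq\epsilon_0d^N$. Also
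\[
E\leq C\int_0^t\beta d^{2N}\,dt'\leq\frac CNd^{2N},\qquad\text{so}\qquad \|w\|^2\leq C\Big(\frac1N+\epsilon_0^2+d\Big)d^{2N}\leq\frac14d^{2N}
\]
for $\epsilon_0$ small and $N$ large. Lemma \ref{high} gives $\YY\leq d^{cN}\leq\frac12$. By (LT), the solution therefore exists and satisfies \eqref{boot} until the first time at which $|y_+|=\epsilon_0d^N$, or until $T$.

At such a first time the crossing is transversal, because
\[
\frac d{dt}\big(|y_+|-\epsilon_0d^N\big)\geq\big(\epsilon_0\lambda-C\beta-2N\epsilon_0\beta\big)d^N>0 .
\]
Let $I_\pm$ be the set of $z$ for which this time is less than $T$ and $\pm y_+>0$ at that time. These sets are disjoint. They are relatively open by transversality and (LT), and each contains one endpoint of the interval of parameters. So some $z$ lies in neither. The corresponding solution exists on $[t_0,T]$ and satisfies $\YY\leq d^{cN}$.

The time $T$ does not depend on $t_0$. On compact subsets of $(0,T]$ these solutions are bounded in $H^{k+1}\times H^{k+1/2}$, and by \eqref{pert} they are equicontinuous in lower norms. A subsequence converges as $t_0\to0$, and the limit is the required solution. \qed

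\section{Proof of Theorems \ref{main} and \ref{main2}}\label{sec5}

\subsection{Proof of Theorem \ref{main}}
Take the solution of Theorem \ref{exact}; we reverse time at the end. Since $k\geq s+2$, it is continuous in $H^s\times H^{s+1}$. For $N$ large, its surface, velocity and pressure differ from those of $\Sigma_t$ by at most $d^{10}$ in $C^3$. For the pressure this follows from its Dirichlet problem and \eqref{res}. It is therefore enough to check the assertions for an admissible surface.

Assertions (a) and (c) follow from Subsection \ref{sec-adm}. The waist has radius $(1+o(1))a$, and $a\approx d/L$ is comparable to $t^m/|\log t|$ with constants depending on $m$. For $R\leq8\rho$ the surface is a normal graph over $\CC_a$ with height in $\OO(\gamma,1)$. With \eqref{s1}, this gives (b).

For (d), use Lemma \ref{compare}(a) with $\delta<3/q$. Since $\|R^{-1}\|_{L^q(\DD_t^+)}\leq Ca^{3/q-1}$,
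\[
\|u-u_0\|_{W^{1,q}(\DD_t^+)}+\|\nabla p+\nabla P_0\|_{W^{1,q}(\DD_t^+)}\leq Cd^{1-\delta}a^{3/q-1}\to0 .
\]
Also $\|u_0\|_{C^1}=O(t)$, because $B_t$ is at rest at $t=0$. The same lemma bounds $\nabla p$ in $L^\infty$. At the top pole $p=\HH$ is bounded, so $p$ is bounded. Next,
\[
|\nabla_\Gamma^2\HH|\leq|\nabla^2p|+|\Theta||\nabla p|\leq C\big(1+d^{1-\delta}R^{-1}+aR^{-2}\big),
\]
and the right-hand side is bounded in $L^2(\Gamma_t)$. Finally, $|\nabla u|\leq Cm/t$ by Lemma \ref{sharp}. Replacing $(t,u)$ by $(-t,-u)$ completes the proof. \qed

\subsection{Proof of Theorem \ref{main2}}
For $t\geq0$ let $\DD_t=B_t\cup B_t'$, where $B_t$ is the solution of Lemma \ref{graze} and $B_t'$ is its mirror image. For $t>0$ the two drops are at distance $2d(t)>0$. For $t\neq0$, and for smooth test functions $f$ and test fields $X$, the classical equations give
\begin{align*}
\frac d{dt}\int_{\DD_t}f&=\int_{\DD_t}\p_tf+u\cdot\nabla f,\\
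\frac d{dt}\int_{\DD_t}u\cdot X&=\int_{\DD_t}\big(u\cdot\p_tX+u\otimes u:\nabla X+p\,\nabla\cdot X\big)-\sigma\int_{\Gamma_t}\dv_\Gamma X .
\end{align*}
By Theorem \ref{main}(c) and (d), the right-hand sides are bounded, and the integrals on the left are continuous at $t=0$. So both identities hold in the sense of distributions on $(-T,T)$.

The energy is constant on each side of $t=0$. The kinetic energy tends to zero from both sides. The area is continuous at $t=0$ by (c), since the part of $\Gamma_t$ in a ball of radius $\epsilon$ about the origin has area $O(\epsilon^2)$. Hence the energy is constant on $[-T,T]$. \qed

\begin{remark}
The pair $B_t\cup B_t'$ also solves \eqref{euler} for $t<0$.\ Reversing time in Theorem \ref{main2}, we see that two smooth disjoint drops can have two different energy-conserving evolutions, each classical except at one point of space-time. In one they touch and separate again. In the other they merge.
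\end{remark}

\begin{thebibliography}{99}
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda. Remarks on the breakdown of smooth solutions for the 3-D Euler equations. {\it Comm. Math. Phys.} {\bf 94} (1984), 61--66.
\bibitem{BG} K. Beyer, M. G\"unther. On the Cauchy problem for a capillary drop. I. Irrotational motion. {\it Math. Methods Appl. Sci.} {\bf 21} (1998), 1149--1183.
\bibitem{CCGGP} A. Carballeira, G. Castro-L\'opez, E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, M. Pasquariello. Self-similar solutions for capillary water waves. arXiv:2611.31192.
\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano. Finite time singularities for water waves with surface tension. {\it J. Math. Phys.} {\bf 53} (2012), 115622.
\bibitem{ChS} Y.-J. Chen, P. H. Steen. Dynamics of inviscid capillary breakup: collapse and pinchoff of a film bridge. {\it J. Fluid Mech.} {\bf 341} (1997), 245--267.
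\bibitem{CS17} C. H. A. Cheng, S. Shkoller. Solvability and regularity for an elliptic system prescribing the curl, divergence, and partial trace of a vector field on Sobolev-class domains. {\it J. Math. Fluid Mech.} {\bf 19} (2017), 375--422.
\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. {\it Rev. Mat. Iberoam.} {\bf 27} (2011), 273--302.
\bibitem{CS07} D. Coutand, S. Shkoller. Well-posedness of the free-surface incompressible Euler equations with or without surface tension. {\it J. Amer. Math. Soc.} {\bf 20} (2007), 829--930.
\bibitem{CS14} D. Coutand, S. Shkoller. On the finite-time splash and splat singularities for the 3-D free-surface Euler equations. {\it Comm. Math. Phys.} {\bf 325} (2014), 143--183.
\bibitem{DDW} J. D\'avila, M. del Pino, J. Wei. Singularity formation for the two-dimensional harmonic map flow into $S^2$. {\it Invent. Math.} {\bf 219} (2020), 345--466.
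\bibitem{DHL} R. F. Day, E. J. Hinch, J. R. Lister. Self-similar capillary pinchoff of an inviscid fluid. {\it Phys. Rev. Lett.} {\bf 80} (1998), 704--707.
\bibitem{Eg} J. Eggers. Nonlinear dynamics and breakup of free-surface flows. {\it Rev. Mod. Phys.} {\bf 69} (1997), 865--929.
\bibitem{Fe} A. B. Ferrari. On the blow-up of solutions of the 3-D Euler equations in a bounded domain. {\it Comm. Math. Phys.} {\bf 155} (1993), 277--294.
\bibitem{Gr} E. Grenier. On the nonlinear instability of Euler and Prandtl equations. {\it Comm. Pure Appl. Math.} {\bf 53} (2000), 1067--1091.
\bibitem{HLY} C. Hao, T. Luo, S. Yang. Classification of finite-time blow-up mechanisms for the incompressible free-boundary Euler equations with surface tension. arXiv:2507.10032.
\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru, M. A. Taylor. Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations. arXiv:2309.05625.
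\bibitem{JL} V. Julin, D. A. La Manna. A priori estimates for the motion of charged liquid drop: a dynamic approach via free boundary Euler equations. arXiv:2111.10158.
\bibitem{Ka} N. Kapouleas. Complete constant mean curvature surfaces in Euclidean three-space. {\it Ann. of Math.} {\bf 131} (1990), 239--330.
\bibitem{KM} J. B. Keller, M. J. Miksis. Surface tension driven flows. {\it SIAM J. Appl. Math.} {\bf 43} (1983), 268--277.
\bibitem{KST} J. Krieger, W. Schlag, D. Tataru. Renormalization and blow up for charge one equivariant critical wave maps. {\it Invent. Math.} {\bf 171} (2008), 543--615.
\bibitem{LZ} C. Luo, K. Zhou. A generalized Beale-Kato-Majda breakdown criterion for the free-boundary problem in Euler equations with surface tension. arXiv:2302.08125.
\bibitem{LY} T. Luo, S. Yang. Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow. arXiv:2610.23605.
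\bibitem{MPP} R. Mazzeo, F. Pacard, D. Pollack. Connected sums of constant mean curvature surfaces in Euclidean 3 space. {\it J. Reine Angew. Math.} {\bf 536} (2001), 115--165.
\bibitem{Me} F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. {\it Comm. Math. Phys.} {\bf 129} (1990), 223--240.
\bibitem{SZ1} J. Shatah, C. Zeng. Geometry and a priori estimates for free boundary problems of the Euler equation. {\it Comm. Pure Appl. Math.} {\bf 61} (2008), 698--744.
\bibitem{SZ3} J. Shatah, C. Zeng. Local well-posedness for fluid interface problems. {\it Arch. Ration. Mech. Anal.} {\bf 199} (2011), 653--705.
\bibitem{St} M. Stolarski. Existence of mean curvature flow singularities with bounded mean curvature. {\it Duke Math. J.} {\bf 172} (2023), 1235--1292.
\bibitem{WZZZ} C. Wang, Z. Zhang, W. Zhao, Y. Zheng. Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary. {\it Mem. Amer. Math. Soc.} {\bf 270} (2021), no. 1318.
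\end{thebibliography}
\end{document}
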